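\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{itemsep=0pt,label=$(\mathrm{\arabic*})$,leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bh}{\mathbf{h}}
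\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ta}{Ta}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Division fields and $\mu$-invariants over CM fields]{Class numbers of
division fields and the vanishing of $\mu$-invariants for abelian extensions
of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a CM field of degree $2d\ge 4$ and let $p$ be an odd prime.
We prove that, for every finite abelian extension of $M$, the $\mu$-invariant
of the ideal class groups vanishes along the $\mathbb{Z}_p^{d+1}$-extension
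generated by the cyclotomic and anticyclotomic towers of $M$. Nothing is
assumed about the decomposition of $p$ or about the conductor. For the
$p^n$-division fields of a class of CM abelian varieties, this removes the
leading term from the asymptotic class number formula. The part played by
elliptic units over an imaginary quadratic field is taken over by CM points on
non-congruence coverings of Shimura curves, which we obtain from Eisenstein
congruences.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$, and let $p$ be an odd
prime. Put $K_n:=K(A[p^n])$ and $h_n:=\ord_p\#\Cl(\cO_{K_n})$. Lower bounds for
$h_n$ in terms of Mordell--Weil and Selmer groups were found in \cite{SY} and
\cite{Oh}. For elliptic curves over $\Q$, Hiranouchi and Ohshita \cite{HO}
determined the growth of one quotient of $\Cl(\cO_{K_n})$ by means of the
Iwasawa invariants of the fine Selmer group.

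Upper bounds for the whole class group are harder. When $A$ has complex
multiplication, Cuoco and Monsky \cite{CM} show that $h_n/[K_n:K]$ converges,
and the limit vanishes if and only if a certain $\mu$-invariant does. (See
\cite{Pe} for a partial non-commutative analogue.) The classical vanishing
theorems for $\mu$ are that of Ferrero and Washington \cite{FW}, for abelian
extensions of $\Q$, and that of Gillard \cite{Gi} and Schneps \cite{Sc}, for
abelian extensions of an imaginary quadratic field in which $p$ splits. These
are the base fields over which explicit units are available. In this paper we
prove such a theorem for abelian extensions of all the other CM fields.

\subsection{The statement of the main theorem}

Let $F$ be a totally real field of degree $d\ge2$, and $M$ a totally imaginary
quadratic extension of $F$. We write $M_\infty^{\cyc}$ for the cyclotomic
$\Z_p$-extension of $M$. We write $M_\infty^-$ for its anticyclotomic
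$\Z_p^d$-extension, that is, the largest multiple $\Z_p$-extension contained in
the ring class fields of $p$-power conductor.

For a $\Z_p^r$-extension $L_\infty$ of a number field $L$, let $X(L_\infty)$ be
the Galois group of the maximal unramified abelian pro-$p$ extension of
$L_\infty$. It is a finitely generated torsion
$\Z_p[\![\Gal(L_\infty/L)]\!]$-module \cite{Gr}. The exponent of $p$ in its
characteristic power series is denoted by $\mu(L_\infty/L)$. Thus
$\mu(L_\infty/L)=0$ if and only if $X(L_\infty)/p$ is a torsion
$\F_p[\![\Gal(L_\infty/L)]\!]$-module.

\begin{thm}\label{thmmain}
Let $p$ be an odd prime, and $L$ a finite abelian extension of $M$.
\begin{enumerate}
\item If $p\nmid[L:M]$, then $\mu(L_\infty/L)=0$ for every $\Z_p^r$-extension
$L_\infty/L$ which contains $M_\infty^-$.
\item Let $[L:M]$ be arbitrary, and let $L'/L$ be a finite Galois extension of
$p$-power degree. Then $\mu(L'_\infty/L')=0$ for every $\Z_p^r$-extension
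$L'_\infty/L'$ which contains $M_\infty^-M_\infty^{\cyc}$.
\end{enumerate}
\end{thm}

The field $L$ need not be CM, and the primes of $F$ above $p$ may split, ramify
or be inert in $M$.

\begin{rem}
Suppose that $p$ is unramified in $F$ and that all primes above $p$ split in
$M$. Hida \cite{H3} proved the vanishing of the \emph{analytic}
$\mu$-invariant of anticyclotomic Katz $p$-adic $L$-functions, under conditions
on the branch character. The anticyclotomic main conjecture \cite{H2} carries
this over to class groups for certain anticyclotomic branch characters. For
general characters, the divisibility proved by Hsieh \cite{Hs} is a lower bound
for Selmer groups, and it does not bound $\mu$. Our proof uses neither Katz's
$L$-function nor a main conjecture.
\end{rem}

Apply Theorem~\ref{thmmain}\,(2) to the compositum of all $\Z_p$-extensions of
$L$. Monsky's theorem \cite{Mo} on the generic value of $\mu$ then gives the
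following.

\begin{cor}\label{corgeneric}
Let $L/M$ be a finite abelian extension. In the projective space of all
$\Z_p$-extensions of $L$, those with positive $\mu$-invariant lie in a finite
union of proper linear subspaces.
\end{cor}

\begin{rem}
Exceptions do occur, by Iwasawa's construction \cite{Iw}. We do not prove that
the cyclotomic $\Z_p$-extension is not among them. We also prove nothing about
the division fields of elliptic curves without complex multiplication. For
recent progress on the cyclotomic $\mu$-invariants of elliptic curves over
$\Q$, see \cite{GZ} and \cite{HY}.
\end{rem}

\subsection{An asymptotic formula for division fields}

Suppose that $A$ has complex multiplication over $K$ by a CM field, and that
the reflex field is $M\subseteq K$. The image of the reflex norm is the
Mumford--Tate group of $A$. Its dimension is at most $d+1$.

\begin{cor}\label{cordiv}
Assume that the Mumford--Tate group of $A$ has dimension $d+1$, and that
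$K(A[p])$ is abelian over $M$. Then there is a rational number $\lambda\ge0$
such that
\[
h_n=\lambda\,n\,p^{dn}+O(p^{dn}),
\]
whereas $[K_n:K]$ has order of magnitude $p^{(d+1)n}$. Moreover, the dual of
the fine Selmer group of $A$ over $K(A[p^\infty])$, in the sense of \cite{CS},
has $\mu$-invariant zero.
\end{cor}

\begin{ex}
The condition on the dimension holds for every simple CM abelian surface.
Next, let $q\ge5$ be a prime and $K=M=\Q(\mu_q)$, and let $A$ be the Jacobian
of $y^2=x^q+a$ with $a\in K^\times$. Its CM type is nondegenerate \cite{Ku}.
Hence Corollary~\ref{cordiv} applies, with $d=(q-1)/2$, to every $a$ and every
odd $p$.
\end{ex}

\subsection{The method}

Modulo $p$, an elliptic unit is the fibre at a CM point of a Kummer covering of
a modular curve. A compact Shimura curve has no units, but it has \'etale
coverings of degree $p$. An Eisenstein congruence provides a covering on which
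$G_F$ acts through one of two characters (Section~\ref{secEis}). We cannot
prescribe which one. However, the fibres at CM points form an Euler system in
either case (Sections~\ref{secKol} and~\ref{secRat}). For the first character,
this Euler system proves the theorem. For the second it is unramified at $p$,
and so it kills more cohomology than the Euler characteristic formula allows.
Hence the first case always occurs. The two characters may agree modulo $p$ on
the decomposition groups above $p$. To separate them, we make the congruence in
characteristic zero, at a point of weight $0$.

The tools have well-known sources. The cusp form in Section~\ref{secEis} is
built in the manner of \cite{W2} and \cite{DDP}. The derivative classes are
Kolyvagin's \cite{Ko}, and the argument with supersingular points goes back to
Ihara \cite{Ih}. The use of Ratner's theorem is due to Vatsal \cite{V1} and
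Cornut \cite{Co}; see also \cite{CV}. Heegner points were applied to
anticyclotomic fine Selmer groups of elliptic curves by Matar \cite{Mat}.
Vatsal \cite{V2} used CM points to exclude coverings of one type for $X_0(N)$.

\subsection*{Notation}
We write $G_K$ for the absolute Galois group of a field $K$, and $c\in G_F$ for
a complex conjugation. The $p$-adic cyclotomic character is $\varepsilon$, and
$\omega$ is its reduction modulo $p$. A hat denotes finite ad\`eles, and a
superscript $p$ or $\ell$ removes the components at these places. We put
$\cO_p:=\cO_F\otimes\Z_p$ and $F_p:=F\otimes\Q_p$. The reciprocity map $\rec$
sends uniformizers to arithmetic Frobenius elements, and we use it to identify
Galois characters with id\`ele class characters. The ring of integers of a
sufficiently large finite extension of $\Q_p$ is denoted by $\cO$, and its
residue field by $\F$. A \emph{Chebotarev set} consists of all but finitely
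many of the primes of $F$ with a given Frobenius class in some finite Galois
extension. Finally, $n(y):=\left(\begin{smallmatrix}1&y\\0&1
\end{smallmatrix}\right)$.

\section{Class groups and Selmer groups}\label{secSel}

Let $H_n$ be the ring class field of $M$ of conductor $p^n$. We put
\[
\cG:=\varprojlim_n\Gal(H_n/M)
=\widehat M^\times/M^\times\widehat F^\times\widehat\cO_M^{\times,p}.
\]
Let $\Delta$ be the torsion subgroup of $\cG$, which is finite. Then
$\Gamma:=\cG/\Delta=\Gal(M_\infty^-/M)$. A prime of $M$ has infinite
decomposition group in $\Gamma$ if it divides $p$ or is split over $F$. Put
$\Omega:=\F[\![\Gamma]\!]$, which is a domain, and let
$\kappa\colon G_M\to\Omega^\times$ be the tautological character.

\begin{defn}
For a character $\chi\colon G_M\to\F^\times$, let $\Omega(\chi)$ be the module
$\Omega$ on which $G_M$ acts through $\kappa\chi$. The \emph{fine Selmer group}
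$\Sel_p(M,\Omega(\chi))$ consists of the classes in $H^1(M,\Omega(\chi))$ which
are unramified outside $p$ and locally trivial above $p$.
\end{defn}

We shall often use the following fact. If an abelian group acts on
$\Omega(\chi)$ through $\kappa\chi$, then its cohomology is killed by
$\kappa\chi(\gamma)-1$ for each of its elements $\gamma$.

\begin{lem}\label{lemSel}
Let $L/M$ be abelian of degree prime to $p$. If $\Sel_p(M,\Omega(\chi))$ is a
torsion $\Omega$-module for every character $\chi$ of $\Gal(L/M)$, then
$\mu(LM_\infty^-/L)=0$.
\end{lem}

\begin{proof}
Otherwise, for some $\chi$, there is a non-zero $G_M$-homomorphism
$X(LM^-_\infty)\to\Omega(\chi)$. Let $N$ be the maximal unramified abelian
pro-$p$ extension of $LM_\infty^-$. The module
$H^2(LM_\infty^-/M,\Omega(\chi))$ is torsion. So a non-zero multiple of our
homomorphism extends to a non-torsion class $x\in H^1(N/M,\Omega(\chi))$. Away
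from $p$, the inertia groups of $N/M$ have order prime to $p$, so that $x$ is
unramified. Above $p$, the decomposition groups of $N/M$ are abelian and have
infinite image in $\Gamma$. Hence a non-zero multiple of $x$ is locally trivial
there.
\end{proof}

The next lemma is a variant of Iwasawa's argument in \cite{Iw}.

\begin{lem}\label{lemup}
Let $L_\infty/L$ be a $\Z_p^r$-extension with $\mu(L_\infty/L)=0$. Let
$L'_\infty\supseteq L_\infty$ be abelian over $L$, with
$\Gal(L'_\infty/L_\infty)$ isomorphic to $\Z_p$ or $\Z/p\Z$. Assume that no
prime of $L$ which ramifies in $L'_\infty/L_\infty$ splits completely in
$L_\infty$. Then $\mu(L'_\infty/L')=0$ for every finite extension $L'/L$ over
which $L'_\infty$ is a multiple $\Z_p$-extension.
\end{lem}

\begin{proof}
Let $\sigma$ generate $\Gal(L'_\infty/L_\infty)$, and put $X':=X(L'_\infty)$.
Let $Y$ be the Galois group of the largest abelian pro-$p$ extension of
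$L_\infty$ which contains $L'_\infty$ and is unramified over it. Then $Y$ is an
extension of $\Gal(L'_\infty/L_\infty)$ by $X'/(\sigma-1)$, and its quotient by
the inertia groups is $X(L_\infty)$. The non-trivial inertia groups fall into
finitely many conjugacy classes. Each is procyclic and is fixed by the
corresponding decomposition group in $\Gal(L_\infty/L)$, which is infinite.
Therefore $Y/p$ and $X'/(p,\sigma-1)$ are torsion over
$\F_p[\![\Gal(L_\infty/L)]\!]$. If $\sigma$ has order $p$, we conclude from
$(\sigma-1)^p\equiv0 \bmod p$. Otherwise we apply Nakayama's lemma at the prime
ideal $(p,\sigma-1)$.
\end{proof}

\begin{lem}\label{lemCheb}
Let $x\in H^1(M,\Omega(\chi))$ be a non-torsion class, unramified almost
everywhere. Let $L/M$ be a finite abelian extension which is Galois over $F$
and splits $\chi$. There is a Chebotarev set of primes $\ell$, each lying under
a place $\lambda$ of $\overline F$ such that $\Fr_\lambda=c$ on $L$, the
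element $\Fr_\lambda^2$ acts trivially on $\Omega(\chi)$, and
$x(\Fr_\lambda^2)\ne0$.
\end{lem}

\begin{proof}
The restriction of $x$ to $N:=G_{LM^-_\infty}$ is a non-zero homomorphism. Since
$c$ acts on $\Gamma$ by inversion, we have $\sigma^2\in N$ for all
$\sigma\in cG_L$. By Chebotarev's theorem and continuity, it suffices to find
one such $\sigma$ with $x(\sigma^2)\neq0$. If there is none, then
$x(cgc)=-x(g)$ for all $g\in N$. Replacing $g$ by $\tau g\tau^{-1}$ with
$\tau\in G_L$, we get $(\kappa(\tau)-\kappa(\tau)^{-1})x(g)=0$ for all $\tau$
and $g$. This is absurd.
\end{proof}

\section{Shimura curves}\label{secShim}

\subsection{Review of known results}\label{ssreview}

Let $B$ be a quaternion algebra over $F$ which contains $M$, is split at
exactly one real place, and is split above $p$. Its group of elements of norm
one is denoted by $B^1$. For a compact open subgroup
$U\subset\widehat B^\times$, let $Y_U/F$ be the Shimura curve with
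\[
Y_U(\mathbb C)=B^\times\backslash(\mathbb C\smallsetminus\mathbb R)
\times\widehat B^\times/U,
\]
normalized as in \cite{YZZ}. It is projective because $d\ge2$. Let $J_U$ be its
Jacobian. Its points are the classes of divisors of degree zero on each
geometric component. We write $\Ta(J_U)$ for the $p$-adic Tate module, and we
identify $\Hom(J_U[p],\F)$ with $H^1(\overline Y_U,\F)$. Correspondences act
covariantly on $J_U$. At a place $v$ where $U_v=GL_2(\cO_v)$, let $T_v$ and
$S_v$ be the Hecke operators attached to $h_v:=\diag(\varpi_v,1)$ and
$\varpi_v$. We use the following facts.

\begin{enumerate}[label=(S\arabic*)]
\item For a suitable fixed point $z_0$ of $M^\times$, the CM points
$P(b):=[z_0,b]$ are defined over $M^{\mathrm{ab}}$, and $\rec(t)P(b)=P(tb)$ for
$t\in\widehat M^\times$.

\item We have $\Ta(J_U)\otimes\Qpb=\bigoplus_\pi\rho_\pi\otimes(\pi^U)^\vee$.
Here $\pi$ runs over the Jacquet--Langlands transfers of Hilbert newforms of
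parallel weight two, and $\rho_\pi(\Fr_v)$ has trace $T_v$ and determinant
$Nv\,S_v$. If $\pi$ is ordinary at $v\mid p$, then $\rho_\pi|_{G_{F_v}}$ has an
unramified quotient of dimension one \cite{W1}. If $B$ ramifies at $v\nmid p$
and $\pi_v$ is an unramified character, then $\rho_\pi|_{G_{F_v}}$ is an
extension of an unramified character $\alpha$ by $\varepsilon\alpha$
\cite{Ca2}.

\item Let $U_\ell=GL_2(\cO_\ell)$. Then $Y_U$ has good reduction at $\ell$, and
$T_\ell=\Fr+N\ell\,S_\ell\Fr^{-1}$ on $J_U(\overline\F_\ell)$. Let
$\pi_1,\pi_2\colon Y_{U\cap h_\ell Uh_\ell^{-1}}\to Y_U$ be the maps induced by
$1$ and $h_\ell$. If $U^\ell$ is small enough, the special fibre of the source
is a union of two copies of that of $Y_U$. On them $(\pi_1,\pi_2)$ equals
$(1,\Fr)$ and $(\Fr,S_\ell)$ respectively. A supersingular point $s$ of the
first copy is glued to $\Fr^{-1}s$ on the second \cite{Ca1}, \cite{Ja}.

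\item Suppose moreover that $\ell$ is inert in $M$. Let $B'\supset M$ be the
totally definite algebra obtained by changing the invariants of $B$ at $\ell$
and at the split real place. Let $\Pi$ be a uniformizer of $B'_\ell$. There is
an isomorphism $\widehat B^{\ell}\simeq\widehat B'^{\ell}$ respecting $M$ for
which the set of supersingular points is
\[
\cS=B'^\times\backslash\widehat B'^\times/U^\ell\cO_{B'_\ell}^\times,
\]
compatibly with the Hecke operators away from $\ell$. The Frobenius acts by
$\Pi$. The point $P(b)$ reduces to the class of
$b^\ell\,\Pi^{\ord_\ell\Nrd b_\ell}$ \cite[\S11]{Ca1}, \cite[\S3]{CV}.
\end{enumerate}

\subsection{The ordinary part}

Let $U_1(p^s)\subset GL_2(\cO_p)$ consist of the matrices with bottom row
$(0,1)$ modulo $p^s$. We consider the levels $U^pU_1(p^s)$ with $s\ge1$, and we
write $Y_s$ and $J_s$ for the curve and its Jacobian. We always take $U^p$
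\emph{neat}: no conjugate of $\widehat F^\times U^pGL_2(\cO_p)$ contains a
non-central elliptic element of $B^\times$. This can be achieved by shrinking
$U^p$ at any one place. Put
\[
\bU:=\sum_{y\in\cO_p/p}n(y)\diag(p,1),\qquad e:=\lim_{m\to\infty}\bU^{m!}.
\]
The $p^d$ terms of $\bU$ have the same determinant, so that $\bU$ kills
$H^0(\overline Y_s,\F)$.

\begin{lem}\label{lemord}
\begin{enumerate}
\item The module $\cT:=\varprojlim_s e\Ta(J_s)\otimes\cO$ is finitely generated
over $\cO[\![1+p\cO_p]\!]$, acting through the centre. It maps onto each
$e\Ta(J_s)\otimes\cO$.
\item The map $eH^1(\overline Y_s,\F)\to\varinjlim_VH^1(\overline Y_V,\F)$,
where $V$ runs over all levels, is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Hida's control theorem \cite{H1}. We recall the argument. For
$s'\ge s$, the operator $\bU^{s'-s}$ at level $U^p(1+p^s\cO_p)U_1(p^{s'})$
factors through $Y_s$, so these two levels have the same ordinary cohomology.
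As $e$ kills $H^0$, the Hochschild--Serre spectral sequence gives
\[
eH^1(\overline Y_s,\F)\simeq eH^1(\overline Y_{s'},\F)^{1+p^s\cO_p}.
\]
Duality and Nakayama's lemma yield (1).

For (2), put $\mathcal Y:=\varprojlim_V\overline Y_V$,
$C:=H^0(\mathcal Y,\F)$ and $N:=n(\cO_p)$. By the above, it remains to consider
$\mathcal Y\to\mathcal Y/N\to\varprojlim_s\overline Y_s$. The second map is a
Galois covering whose group commutes with $\bU$. The kernel on $H^1$ is the
first cohomology of this group with values in $C$, and $\bU$ kills it. For the
first map the kernel is $\Hom(N,C)$. On it $\bU$ acts through the isomorphism
$pN\simeq N$ and the transfer $N\to pN$. This transfer is multiplication by
$p^d$. Since $d\ge2$, the action is again zero.
\end{proof}

\subsection{A local condition}

For an abelian variety $J/F$ and a finite place $v$, let $\Ta^0_v(J)$ be the
smallest saturated $G_{F_v}$-submodule of $\Ta(J)$ such that inertia acts on
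the quotient through a finite group. It is functorial in $J$.

\begin{defn}
A homomorphism $\xi\colon J[p]\to\F$ on which $G_F$ acts by a character is
\emph{\'etale at $v$} if it kills the image of $\Ta_v^0(J)$.
\end{defn}

\begin{lem}\label{lemetale}
Let $\xi$ be \'etale at $v$. Let $E/F_v$ be a finite extension over which $J$
has split semistable reduction. Then $\xi$ sends the Kummer class of every
point of $J(E)$ to an unramified class.
\end{lem}

\begin{proof}
By Raynaud's uniformization, $J(E)$ is a quotient of $G(E)$, where $G$ is an
extension of an abelian scheme $A'$ by a torus. The module $\Ta_v^0(J)$
contains the Tate module of the torus. For $v\nmid p$, this follows from the
non-degeneracy of the monodromy pairing. For $v\mid p$, Tate's theorem on
$p$-divisible groups shows that $\Ta_v^0(J)$ contains the Tate module of the
whole connected part of $G[p^\infty]$. Hence the restriction of $\xi$ to $G[p]$
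factors through the maximal \'etale quotient of $A'[p]$. The class in question
thus comes from a torsor over $\cO_E$ under an \'etale group scheme.
\end{proof}

\section{Eisenstein coverings}\label{secEis}

From now on we fix a character $\chi\colon G_M\to\F^\times$. We put
\[
\psi:=(\chi^c)^{-1},\qquad \psi_0:=\psi|_{\mathbb A_F^\times}.
\]
Then $\psi_0$ is a totally even character of $G_F$, and
$\psi_0|_{G_M}=\psi\psi^c$. Let $\fn$ be the prime-to-$p$ part of its
conductor. Let $R$ be the set of primes $v\nmid p$ of $F$ above which $\chi$
ramifies, together with one further prime $v\nmid p$ which splits in $M$. All
prime factors of $\fn$ lie in $R$.

\subsection{A cuspidal family through an Eisenstein point}

Let $\eta_0$ be the Teichm\"uller lift of $\psi_0\omega^2$, and put
$\Lambda:=\cO[\![\Gal(F^{\cyc}_\infty/F)]\!]$. For a multiple $\mathfrak m$ of
$\fn$ prime to $p$, consider the ordinary $\Lambda$-adic Hilbert cusp forms of
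tame level $\mathfrak m$ whose tame central character is the Teichm\"uller lift
of $\psi_0$. Let $\bh(\mathfrak m)$ be the $\Lambda$-algebra generated by $\bU$
and the $T_v$ ($v\nmid\mathfrak mp$) acting on these forms. By \cite{H1} and
\cite{W1}, it is finite and torsion-free over $\Lambda$, and it carries a
pseudo-representation of $G_F$ with $\mathrm{tr}(\Fr_v)=T_v$. Its arithmetic
points of weight $k\ge2$ are exactly the eigensystems of the corresponding
classical ordinary cusp forms of parallel weight $k$.

\begin{prop}\label{propEis}
There exist a finite order character $\zeta$ of $\Gal(F_\infty^{\cyc}/F)$, a
prime $w\notin R$ not dividing $p$, and an irreducible component $\mathbf I$ of
$\bh(\fn w)$ with the following properties. Put $\eta:=\eta_0\zeta$.
\begin{enumerate}
\item We have $\eta(w)=1$. The prime $w$ splits in $M$ if $d$ is odd, and is
inert in $M$ if $d$ is even.
\item There is a continuous homomorphism $\phi\colon\mathbf I\to\cO$ with
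\[
\phi(T_v)=1+\eta(v)Nv^{-1},\qquad \phi(S_v)=\eta(v)Nv^{-2},\qquad \phi(\bU)=1.
\]
\item If $d$ is even, then almost all weight two specializations of
$\mathbf I$ are unramified twists of the Steinberg representation at $w$.
\end{enumerate}
\end{prop}

\begin{proof}
Galois representations of cusp forms are irreducible. So only finitely many
$\Qpb$-points of $\bh(\fn)$ satisfy $T_v=1+Nv\,S_v$ for all $v\nmid\fn p$.
Choose $\zeta$ ramified at every prime above $p$, and such that none of these
points has $S_v=\eta(v)Nv^{-2}$ for all $v$. The character $\eta$ is totally
even. To obtain (1), take $w$ with Frobenius $1$ or $c$ in the field cut out by
$M$ and $\eta$.

For even $k\ge4$, let $E_k$ be the Eisenstein series with Fourier coefficients
\[
c(\mathfrak a,E_k)=\sum_{\mathfrak b\mid\mathfrak a}
\eta(\mathfrak b)N\mathfrak b^{k-1}.
\]
Let $E_k|w$ be the form with coefficients $c(\mathfrak a/w,E_k)$. The
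normalized constant terms, which are multiplicative in products of forms, are
computed at all cusps in \cite{DK}. That of $E_k$ is $2^{-d}L(1-k,\eta)$ times
a function of the cusp which does not depend on $k$. That of $E_k|w$ is the
same at the cusps of type $\infty$ at $w$. At the other cusps it is multiplied
by $\eta(w)^{-1}Nw^{-k}=Nw^{-k}$. The same formulas hold for the trivial
character, and then the function of the cusp is $1$.

The Deligne--Ribet function $L_p(s,\eta)$ is continuous on $\Z_p$ and has
finitely many zeros. For positive multiples $k$ of $p-1$ it satisfies
$L_p(1-k,\eta)=L(1-k,\eta)$, because $\eta$ ramifies above $p$ \cite{DR}. Fix a
multiple $k_0\ge4$ of $p-1$ with $L_p(1+k_0,\eta)\ne0$. Let $G$ be the
Eisenstein series of level one and weight $k_0$ whose constant terms are all
$1$. Then
\[
g_k:=E_k-E_k|w-
\frac{L(1-k,\eta)\,(1-Nw^{-k})}{L(1-k+k_0,\eta)\,(1-Nw^{-k_0})}\,
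E_{k-k_0}\cdot(G-G|w)
\]
is a cusp form. Take $k=(p-1)p^j$ and let $j\to\infty$. The fraction tends to
$0$, and the coefficients of $E_{k-k_0}(G-G|w)$ remain bounded. Hence
$g_k\equiv E_k-E_k|w \bmod p^{m_j}$, with $m_j\to\infty$. The map
$T\mapsto c(\cO_F,g_k|T)$ therefore induces a homomorphism
$\bh(\fn w)\to\cO/p^{m_j}$ with $T_v\mapsto1+\eta(v)Nv^{k-1}$ and
$\bU\mapsto1$. In the limit we obtain $\phi$. Let $\mathbf I$ be any component
through which it factors. This proves (2).

A specialization of $\mathbf I$ has conductor at most $w$ at $w$, and its
central character is unramified there. So it is either unramified at $w$ or as
in (3). Suppose that infinitely many weight two specializations are unramified
at $w$. They are Zariski dense in $\mathbf I$. Hence $\phi$ agrees with a
$\Qpb$-point of $\bh(\fn)$ on $\Lambda$ and on all $T_v$ with $v\nmid\fn wp$.
By Chebotarev's theorem, this point also satisfies $T_w=1+Nw\,S_w$. This
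contradicts the choice of $\zeta$.
\end{proof}

\subsection{Construction of the covering}

Let $B$ be split at exactly one real place. We require it to be split at all
finite places if $d$ is odd, and at all finite places but $w$ if $d$ is even.
Fix an embedding $M\subset B$. For $v\in R$, put $Z_v:=M_v^\times$ if $v$ is
not split in $M$, and $Z_v:=F_v^\times\cO_{M_v}^\times$ if it is. Set
$Z:=\widehat F^\times\prod_{v\in R}Z_v$.

We use neat levels $U^p=\prod U_v$ of the following kind. For $v\in R$, the
group $U_v$ is normalized by $Z_v$. For $v\notin R$, it contains
$\cO_{M_v}^\times$ and is maximal compact, except that $U_w$ is an Iwahori
subgroup when $d$ is odd. The group $Z$ then acts on $Y_s$ on the right.

\begin{prop}\label{propxi}
There exist such a level $U=U^pU_1(p^s)$, a character
$\nu\in\{1,\omega\psi_0\}$ of $G_F$, and a non-zero homomorphism
$\xi\colon J_U[p]\to\F$ with the following properties.
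\begin{enumerate}
\item $\xi(\sigma Q)=\nu(\sigma)\xi(Q)$ for $\sigma\in G_F$, and
$\xi(Qz)=\psi(z)\xi(Q)$ for $z\in Z$.
\item $\xi\circ\bU=\xi$, and $\xi\circ T_v=(1+\omega\psi_0(v))\xi$ for
$v\nmid pw$ outside $R$.
\item If $\nu=1$, then $\xi$ is \'etale at all $v\mid p$. If
$\nu=\omega\psi_0$ and $d$ is even, then $\xi$ is \'etale at $w$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{(The choice of the level)}
By Proposition~\ref{propEis}, infinitely many weight two specializations $\pi$
of $\mathbf I$ transfer to $B$. The central character of such a $\pi$ is the
Teichm\"uller lift of $\psi_0$ times a character $\zeta'^2$, where $\zeta'$ has
$p$-power order and is unramified outside $p$. Let $\psi_\pi$ be the
Teichm\"uller lift of $\psi$ times $\zeta'\circ N_{M/F}$. It lifts $\psi$ and
extends the central character.

Let $v\in R$. The conductor of $\pi_v$ equals that of its central character.
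So $\pi_v$ is an irreducible principal series, induced from a character $\beta$
of a Borel subgroup $\mathsf B$ whose restriction to the diagonal units does
not depend on $\pi$. Choose $g$ such that $\mathsf Bg\in\mathbb P^1(F_v)$ is
not fixed by $M_v^\times$. Its $Z_v$-orbit is compact and open, with stabilizer
$F_v^\times$. The function $bgz\mapsto\beta(b)\psi_\pi(z)$ on
$\mathsf BgZ_v$, extended by zero, is a $\psi_\pi$-eigenvector of $Z_v$ in
$\pi_v$. It is fixed by an open subgroup $U_v$ independent of $\pi$. Shrinking
these groups, we may assume that $Z_v$ normalizes $U_v$ and that $U^p$ is neat.

\smallskip\noindent\textbf{(Specialization at $\phi$)}
Let $\cT_\psi$ be the direct summand of $\cT$ on which $Z$ acts residually
through $\psi$. By (S2) and Lemma~\ref{lemord}, it is finitely generated, and
the eigensystems of all our $\pi$ lie in its support. They are Zariski dense in
$\mathbf I$, so $\phi$ lies in the support too. Thus the largest quotient $V$
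of $\cT_\psi\otimes\Q$ on which the centre, $\bU$ and the $T_v$ act through
$\phi$ is non-zero and finite-dimensional.

By (S3) and Chebotarev's theorem,
$(\sigma-1)(\sigma-\eta\varepsilon^{-1}(\sigma))$ kills $V$ for all
$\sigma\in G_F$. Apply the Brauer--Nesbitt theorem to
$V\oplus V^\vee(\eta\varepsilon^{-1})$. It shows that each constituent of $V$
is $1$ or $\eta\varepsilon^{-1}$. After enlarging $\cO$, we therefore find a
continuous surjection $\Xi\colon\cT_\psi\to\cO$ which factors through $V$, is
an eigenvector of $Z$, and transforms under $G_F$ by a character
$\widetilde\nu\in\{1,\eta\varepsilon^{-1}\}$. Its reduction factors through
$e\Ta(J_s)\otimes\cO$ for all large $s$. This gives $\xi$ satisfying (1) and
(2), where $\nu$ is the reduction of $\widetilde\nu$.

\smallskip\noindent\textbf{(The local conditions)}
Put $\cT_v^0:=\varprojlim_se\Ta_v^0(J_s)\otimes\cO$, and extend $\Xi$ to $\cT$
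by zero on the other summands. Let $v\mid p$. By (S2), inertia acts on
$\cT_v^0$ through the determinant, that is, through $\varepsilon$ times the
central character. Under $\phi$ this becomes $\eta\varepsilon^{-1}$, which is
non-trivial on inertia. So $\Xi(\cT_v^0)=0$ if $\widetilde\nu=1$.

Let $d$ be even. By (S2), $\Fr_w^2$ acts on $\cT_w^0$ as $Nw^2S_w$, and
$\phi(Nw^2S_w)=1$. On the other hand,
$\eta\varepsilon^{-1}(\Fr_w^2)=Nw^{-2}$. So $\Xi(\cT_w^0)=0$ if
$\widetilde\nu=\eta\varepsilon^{-1}$.

By compactness, the image of $e\Ta^0_v(J_s)\otimes\cO$ in $\F$ equals that of
$\cT_v^0$ for large $s$. This proves (3).
\end{proof}

\section{Kolyvagin classes}\label{secKol}

We fix $U$, $\nu$ and $\xi$ as in Proposition~\ref{propxi}, and put $J:=J_U$.
Pushing out multiplication by $p$ along $\xi$, we get an extension of group
schemes over $F$,
\[
0\longrightarrow\F(\nu)\longrightarrow\widetilde J\longrightarrow J
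\longrightarrow0.
\]
The group $Z$ and the operators $\bU$ and $T_v$ act on it.

We call $\ell\nmid pw$ a \emph{Kolyvagin prime} if $\ell\notin R$, if $\ell$ is
unramified in the field cut out over $M$ by $\chi$, $\chi^c$ and $\omega$, and
if its Frobenius in this field is conjugate to $c$. Then $\ell$ is inert in
$M$, and
\begin{equation}\label{eqKol}
N\ell\equiv-1 \bmod p,\qquad \psi_0(\ell)=1,\qquad \nu(\ell)=\nu(c)=\pm1 .
\end{equation}
In particular, $T_\ell$ kills $\F\subset\widetilde J$. It therefore induces a
map $\widetilde T_\ell\colon J\to\widetilde J$.

\subsection{A function on the supersingular points}

Fix a Kolyvagin prime $\ell$ and a place $\lambda\mid\ell$ of $\overline F$.
Let $\Div^0(\cS)$ be the group of supersingular divisors of degree zero on each
component. On $\cS$ we have $\Fr^2=S_\ell$. So for $D\in\Div^0(\cS)$, and any
lift $\widetilde D\in\widetilde J(\overline\F_\ell)$ of its class, the element
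\[
r_\ell(D):=(\Fr-S_\ell\Fr^{-1})\widetilde D
\]
lies in $\F$. By \eqref{eqKol}, it does not depend on the lift. Modulo $p$, the
operator $\bU$ sends every supersingular point into $\Div^0(\cS)$. Hence
$f_\ell:=r_\ell\circ\bU$ is a function on $\cS$, and its linear extension
restricts to $r_\ell$. We view $f_\ell$ as a function on
$\widehat B'^\times$. It satisfies
\begin{equation}\label{eqf}
\bU f_\ell=f_\ell,\qquad f_\ell(bz)=\psi(z)f_\ell(b)\quad(z\in Z),\qquad
f_\ell(b\Pi)=\nu(c)f_\ell(b).
\end{equation}

The non-vanishing of $f_\ell$ is a form of Ihara's lemma at an Eisenstein
ideal. We need it only for one $\ell$ in a given Chebotarev set, and for this
the following theorem suffices.

\begin{thm}[Prasad--Rapinchuk {\cite[Theorem B]{PR}}]\label{thmPR}
Let $S$ be a set of places of $F$ which contains the infinite places and a
Chebotarev set, but no finite place where $B$ ramifies. Then every subgroup of
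finite index in an $S$-arithmetic subgroup of $B^1$ contains an $S$-congruence
subgroup.
\end{thm}

The group $B^1$ is an inner form, so the condition of \cite{PR} on the
Frobenius class is empty. The Margulis--Platonov conjecture, which is assumed
there, holds for $B^1$ by \cite{Ma}.

\begin{prop}\label{propIhara}
Every Chebotarev set $\cL$ of Kolyvagin primes contains a prime $\ell$ with
$f_\ell\ne0$.
\end{prop}

\begin{proof}
Put $a:=\nu(c)$. We first show that $r_\ell=0$ implies
\begin{equation}\label{eqIhara}
\pi_2^*\xi=a\,\pi_1^*\xi\quad\text{in }
H^1(\overline Y_{U\cap h_\ell Uh_\ell^{-1}},\F).
\end{equation}
By Lemma~\ref{lemord}\,(2), we may shrink $U$ away from $p\ell$ to prove this.
The class $\pi_2^*\xi-a\pi_1^*\xi$ is that of the pull-back of
$\widetilde J\to J$ under $D\mapsto\pi_2D-a\pi_1D$. This torsor is \'etale over
the integral model, so it suffices to trivialize it on the geometric special
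fibre. The endomorphisms $\Fr-a$ and $S_\ell-a\Fr$ of $\widetilde J$ kill $\F$.
By (S3), they provide sections of the torsor on the first and second copies
respectively. On a divisor $D\in\Div^0(\cS)$ of crossing points, the two
sections differ by
\[
(\Fr-a)\widetilde D-(S_\ell-a\Fr)\Fr^{-1}\widetilde D=r_\ell(D)=0.
\]
After a translation on each component they therefore glue, and
\eqref{eqIhara} follows.

Now suppose that $f_\ell=0$ for all $\ell\in\cL$. For $b\in\widehat B^\times$,
the class $\xi$ defines a homomorphism $\xi_b$ from
$\Gamma_b:=B^1\cap bUb^{-1}$ to $\F$. By \eqref{eqIhara}, we have
$\xi_{bh_\ell}=a\xi_b$ on $\Gamma_b\cap\Gamma_{bh_\ell}$. For a finite set
$\cL_0\subset\cL$, consider the group
\[
B^1\cap b\Bigl(U\prod_{\ell\in\cL_0}B_\ell^\times\Bigr)b^{-1}.
\]
It acts on a product of trees. By strong approximation, a cube is a strict
fundamental domain, so the group is the colimit of the stabilizers of the
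faces. The vertex stabilizers are the groups $\Gamma_{bh_I}$, where
$I\subseteq\cL_0$ and $h_I:=\prod_{\ell\in I}h_\ell$. The maps
$a^{\#I}\xi_{bh_I}$ agree along the edges, and hence they glue.

Letting $\cL_0$ grow, we extend $\xi_b$ to an $S$-arithmetic group, where $S$
consists of $\cL$ and the infinite places. By Theorem~\ref{thmPR}, each $\xi_b$
vanishes on a congruence subgroup. By Chevalley's theorem on the units of $F$,
the class $\xi$ then dies on some $\overline Y_V$. This contradicts
Lemma~\ref{lemord}\,(2).
\end{proof}

\subsection{The derivative classes}

For $n\ge s$, put
$W_n:=\widehat F^\times\widehat\cO_M^{\times,p}(1+p^n\cO_{M,p})$. If
$\beta\in M^\times\cap W_n$, then $\beta/\bar\beta$ is a root of unity
congruent to $1$ modulo $p$, so that $\beta\in F^\times$. Hence
$\Gal(M^{\mathrm{ab}}/H_n)=W_n/\overline{F^\times}$. For $\sigma\in G_{H_n}$,
write $\sigma|_{M^{\mathrm{ab}}}=\rec(zt)$ with $z\in\widehat F^\times$ and
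$t\in\widehat\cO_M^{\times,p}(1+p^n\cO_{M,p})$. We set
\[
z(\sigma):=z\prod_{v\in R}t_v\in\Aut(Y_U),\qquad
j(\sigma):=t_\ell\in C:=
\cO_{M_\ell}^\times/\cO_{F_\ell}^\times(1+\ell\cO_{M_\ell}).
\]
These are well-defined homomorphisms. The group $C$ is cyclic of order
$N\ell+1$, and the inertia group at $\lambda$ maps onto it. Fix a surjective
homomorphism $\log\colon C\to\F_p$. Let $H'/H_s$ be the finite extension cut
out by $z$ and $j$. It is unramified outside $R$, $p$ and $\ell$, and $z$ is
unramified at $\ell$.

\begin{lem}\label{lemKol}
Let $t_0\in\widehat M^\times$, $g\in GL_2(F_p)$ and $u\in SL_2(F_p)$. For all
large $n$ there is a class $\mathbf c\in H^1(H_n,\F(\nu\psi^{-1}))$ with the
following properties.
\begin{enumerate}
\item Its restriction to $H'H_n$ is the image under $\xi$ of the Kummer class
of a point of $J(H'H_n)$.
\item Let $\tau\in G_M$ restrict to $\rec(t)$ on $M^{\mathrm{ab}}$, and let
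$\sigma$ lie in the inertia group at $\lambda$. Then
\[
(\tau\mathbf c)(\sigma)
=\psi(t)^{-1}\bigl(f_\ell(tt_0g)-f_\ell(tt_0gu)\bigr)\log j(\sigma).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $D:=P(t_0g)-P(t_0gu)$. For $i\in C$, put
$D_i:=P(t_0g\,ih_\ell)-P(t_0gu\,ih_\ell)$. Then $\sum_iD_i=T_\ell D$. Let
$G_{H_n}$ act on $J$ and $\widetilde J$ by $\sigma*Q:=(\sigma Q)z(\sigma)^{-1}$.
On $\F$ this action is through $\nu\psi^{-1}$. If $n$ is large, then (S1) gives
$\sigma*D=D$ and $\sigma*D_i=D_{j(\sigma)i}$.

Consider the families $(y_i)_{i\in C}$ in $\widetilde J(\overline F)$ such that
$y_i$ lifts $D_i$ and $\sum_iy_i=\widetilde T_\ell D$. They form a
$G_{H_n}$-equivariant torsor under the module of families $(a_i)\in\F^C$ with
sum zero. On this module the map $(a_i)\mapsto\sum_ia_i\log i$ is invariant
under translation by $C$. Let $\mathbf c$ be the image of the torsor under this
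map. It is represented by the cocycle
\[
\sigma\longmapsto\sum_{i\in C}
\bigl(\sigma*y_{j(\sigma)^{-1}i}-y_i\bigr)\log i .
\]
Lifting the numbers $\log i$ to integers, we obtain (1) for the point
$\sum_i(\log i)D_i$.

Transport of structure shows that $\tau\mathbf c$ is $\psi(t)^{-1}$ times the
class attached to $\tau D$. So it suffices to prove (2) for $\tau=1$. By (S4),
all $D_i$ reduce to $\Fr\,\overline D$. Choose a lift $\widetilde D$ of
$\overline D$. Let $y_i^0$ be the lift of $D_i$ which reduces to
$\Fr\,\widetilde D$. By (S3) and \eqref{eqKol}, we have in $\F$
\[
\widetilde T_\ell D-\sum_iy_i^0
=\bigl(T_\ell-(N\ell+1)\Fr\bigr)\widetilde D
=-N\ell\,r_\ell(\overline D)=r_\ell(\overline D).
\]
We may thus take $y_1=y_1^0+r_\ell(\overline D)$, and $y_i=y_i^0$ for $i\ne1$.
Inertia permutes the $y_i^0$, since it does not change reductions. Hence
$\mathbf c(\sigma)=r_\ell(\overline D)\log j(\sigma)$.
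\end{proof}

\section{The distribution of CM points}\label{secRat}

Let $\ell$ be a Kolyvagin prime with $f:=f_\ell\neq0$. By \eqref{eqf}, for
$g\in GL_2(F_p)$ the function $t\mapsto\psi(t)^{-1}f(tg)$ on
$\widehat M^\times$ descends to a locally constant function on $\cG$. Put
$N_\Delta:=\sum_{\delta\in\Delta}\delta$. Multiplication by $N_\Delta$ embeds
$\Omega$ in the algebra $\F[\![\cG]\!]$ of measures on $\cG$. This section is
devoted to the following statement.

\begin{prop}\label{propRat}
Let $a\in\Omega$ be non-zero, and put $\mathbf m:=N_\Delta a$. There exist
$t_0\in\widehat M^\times$ and $g\in GL_2(F_p)$ such that
\[
\int_{\cG}\psi(t)^{-1}f(tt_0g)\,d\mathbf m(t)\ne0 .
\]
\end{prop}

We need a density lemma in the style of \cite{V1} and \cite{Co}, for all primes
above $p$ at once. Put $G:=SL_2(F_p)$. Let $\cR$ be the set of
$g\in GL_2(F_p)$ such that, for all $v\mid p$ and $y\in\cO_v$, the vector
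$g_v\binom y1$ is not a common eigenvector of $M_v$.

\begin{lem}\label{lemdense}
Let $\Gamma_i'\subset B'^1$ be $p$-arithmetic subgroups, and let
$b_i\in GL_2(F_p)$, for $1\le i\le m$. Assume that
$b_ib_j^{-1}\notin B'^\times F_p^\times$ whenever $i\ne j$. Put
$\Gamma_i:=b_i^{-1}\Gamma_i'b_i$. Then the diagonal image of $\cR\cap G$ is
dense in $\prod_i\Gamma_i\backslash G$.
\end{lem}

\begin{proof}
The $\Gamma_i$ are cocompact lattices in $G$. No two of them are commensurable.
Indeed, a subgroup of finite index in $\Gamma_j'$ spans $B'$ over $F$. So
commensurability would force $b_ib_j^{-1}$ to normalize $B'$, and the
Skolem--Noether theorem would contradict our assumption.

By Ratner's theorem \cite[Theorem 2]{Ra}, the closure of the diagonal image of
$G$ is the orbit of the origin under a closed subgroup $H\subseteq G^m$
containing the diagonal. This orbit is compact, so $H\cap\prod\Gamma_i$ is
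cocompact in $H$. The Lie algebra of $H$ is stable under the diagonal. Hence it
has the form $\bigoplus_{v\mid p}\mathfrak{sl}_2(F_v)\otimes_{F_v}A_v$, where
$A_v\subseteq F_v^m$ is an $F_v$-subalgebra. If $A_v=F_v^m$, then $H$ meets each
factor of $SL_2(F_v)^m$ in an open normal subgroup, and so it contains
$SL_2(F_v)^m$. Otherwise two coordinates $i\neq j$ agree on $A_v$. Since $H$
normalizes its Lie algebra, we then have $u_{i,v}=\pm u_{j,v}$ for all
$u\in H$.

Let $m=2$, and suppose that the second alternative holds at some place $v$. Let
$H_0$ be the kernel of the first projection $H\to G$. The lattice
$H\cap(\Gamma_1\times\Gamma_2)$ has discrete image in $G$, so it meets $H_0$ in
a cocompact subgroup. This subgroup is finite, because an element of $\Gamma_2$
with $v$-component $\pm1$ is $\pm1$. Thus $H_0$ is compact, and the second
alternative holds at every place above $p$. Then the diagonal has finite index
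in $H$, and $\Gamma_1$ is commensurable with $\Gamma_2$. This is false, so
$H=G^2$.

For general $m$, it follows that the orbit of $H$ maps onto the product of any
two factors. By Baire's theorem, no relation $u_{i,v}=\pm u_{j,v}$ can hold on
$H$. Hence $H=G^m$.

Finally, let $\mathcal Z$ be the closure of the image of $\cR\cap G$. For each
$v\mid p$, choose three disjoint $SL_2(F_v)$-translates of the disc
$\cO_v\subset\mathbb P^1(F_v)$. Since $M_v^\times$ has at most two fixed
points, this shows that finitely many right translates of $\cR\cap G$ cover
$G$. So $\mathcal Z$ has positive measure. It is stable under right
multiplication by $\diag(p,p^{-1})$. This element is mixing on each factor by
the Howe--Moore theorem, and hence it is ergodic on the product. Therefore the
closed set $\mathcal Z$ is the whole space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propRat}]
Suppose that all the integrals vanish.

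\smallskip\noindent\textbf{(Removing $a$)}
We claim that
\begin{equation}\label{eqDelta}
\sum_{\delta\in\Delta}\psi(\delta)^{-1}f(\delta tg)=0
\qquad(t\in\widehat M^\times,\ g\in\cR),
\end{equation}
where each $\delta$ is represented by an id\`ele. Let $g\in\cR$. The algebra
$g^{-1}M_pg$ contains a unique matrix of the form
$X=\left(\begin{smallmatrix}\alpha&1\\\beta&0\end{smallmatrix}\right)$, and
\[
1+yX=n(y)\begin{pmatrix}1+\alpha y-\beta y^2&0\\\beta y&1\end{pmatrix}.
\]
Put $a_m:=\diag(p^m,1)$, and let $m_0$ be large in terms of $s$, $\alpha$ and
$\beta$. For $y\in p^{m_0}\cO_p$ and $m\ge0$, we get
\[
f(tg(1+yX)a_m)=f(tg\,n(y)a_m).
\]
For $m\ge m_0$, the elements $g(1+yX)g^{-1}$ with $y\in p^m\cO_p$ are killed by
$\psi$, and they map bijectively onto an open subgroup $\cG(m)$ of $\cG$. The
cosets of $\cG(m+1)$ in $\cG(m)$ correspond to the classes of $y$ modulo
$p^{m+1}$. So the relation $\bU f=f$ says that
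\[
\theta(t\,\cG(m)):=\psi(t)^{-1}f(tga_m)\qquad(m\ge m_0)
\]
defines a measure $\theta\in\F[\![\cG]\!]$. Our supposition gives
$N_\Delta a^\iota\theta=0$, where $\iota$ is induced by inversion. Since
$\Omega$ is a domain, $N_\Delta\theta=0$. This is \eqref{eqDelta} for $ga_m$.

Apply this to $g\,n(y)$ with $y\in\cO_p$. By compactness, one $m_0$ serves for
all $y$. Summing over $y$ modulo $p^m$ and using $\bU^mf=f$, we obtain
\eqref{eqDelta} for $g$.

\smallskip\noindent\textbf{(The primes ramified in $M$)}
Let $\Delta_0\subseteq\Delta$ be the $2$-group generated by uniformizers
$\pi_v\in M_v$ at the primes $v\nmid p$ which ramify in $M$. Put
\[
f_1:=\prod_{v}\bigl(1+\psi(\pi_v)^{-1}\pi_v\bigr)f ,
\]
where $v$ runs over those of these primes which are not in $R$, and $\pi_v$
acts by right translation.

We have $f_1\ne0$. Indeed, suppose that the factor at $v$ kills a partial
product $f'$. Then $f'$ is invariant under $U_v$ and $\pi_vU_v\pi_v^{-1}$, and
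hence under $SL_2(F_v)$. By strong approximation it factors through the reduced
norm, so that $f'=\bU f'=0$.

The function $f_1$ satisfies \eqref{eqf} and \eqref{eqDelta}. In addition,
$\psi(t)^{-1}f_1(tg)$ is invariant under $\Delta_0$. Let the id\`eles
$\delta_1=1,\delta_2,\dots,\delta_m$ represent $\Delta/\Delta_0$. As $p$ is
odd, we get
\begin{equation}\label{eqDelta1}
\sum_{i=1}^m\psi(\delta_i)^{-1}f_1(\delta_itu)=0
\qquad(t\in\widehat M^\times,\ u\in\cR\cap G).
\end{equation}

\smallskip\noindent\textbf{(Independence of the remaining terms)}
Suppose that $\delta:=\delta_i\delta_j^{-1}$ has
$\delta_p\in B'^\times F_p^\times$. Since $\delta_p$ commutes with $M$, it lies
in $M^\times F_p^\times$. Changing the representative, we may assume that
$\delta_p=1$. Some power of $\delta$ lies in
$\beta\widehat F^\times\widehat\cO_M^{\times,p}$ with $\beta\in M^\times$, and
the component at $p$ shows that $\beta\in F^\times$. So each $\delta_v$ has
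finite order in $M_v^\times/F_v^\times\cO_{M_v}^\times$. It follows that
$\delta\in\Delta_0$, that is, $i=j$.

Thus Lemma~\ref{lemdense} applies to the functions $u\mapsto f_1(\delta_itu)$,
with $b_i=(\delta_it)_p$. It shows that \eqref{eqDelta1} remains true when $u$
is replaced by independent variables $u_i\in G$. In particular, $f_1$ is
constant on $tG$. Up to the centre, $\bU^2$ is a sum of $p^{2d}$ elements of
$G$. So this constant is zero.

By strong approximation, $f_1(b)=0$ whenever $\Nrd b$ lies in
$F_{+}^\times N_{M/F}(\widehat M^\times)$, where $F_+^\times$ denotes the
totally positive elements. This subgroup of $\widehat F^\times$ has index two.
It does not contain $\Nrd\Pi$, because $\ell$ is inert. The last relation in
\eqref{eqf} now gives $f_1=0$, which is a contradiction.
\end{proof}

\section{Proof of the main results}\label{secpf}

\subsection{The reciprocity law}

Let $\Sigma$ consist of the primes of $F$ above $p$, together with $w$ if $d$
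is even. Put $\chi':=\omega\nu^{-1}\psi$. Thus $\chi'=\chi$ if
$\nu=\omega\psi_0$, and $\chi'=\omega\psi$ if $\nu=1$.

\begin{prop}\label{propkey}
Let $x\in H^1(M,\Omega(\chi'))$ be unramified outside $R$ and $p$. Assume that
for each $v\in\Sigma$, either $x$ is locally trivial above $v$ or $\xi$ is
\'etale at $v$. Then $x$ is a torsion class.
\end{prop}

\begin{proof}
Suppose that $x$ is not torsion. By Lemma~\ref{lemCheb} and
Proposition~\ref{propIhara}, there is a Kolyvagin prime $\ell$ with
$f_\ell\ne0$ and $a:=x(\Fr_\lambda^2)\neq0$. We remain free to multiply $x$ by
a non-zero element of $\Omega$.

By Shapiro's lemma, $N_\Delta x$ gives classes $x_n\in H^1(H_n,\F(\chi'))$. For
$\tau\in\Gal(H_n/M)$, the value $(\tau x_n)(\Fr_\lambda^2)$ is the coefficient
of $\tau$ in the image of $\mathbf m:=N_\Delta a$. Let $\mathbf c$ be any of
the classes of Lemma~\ref{lemKol}. The cup product $x_n\cup\mathbf c$ lies in
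$H^2(H_n,\F(\omega))$. We show that, after one multiplication of $x$, its local
invariants vanish above every $v\ne\ell$, for all $n$ and $\mathbf c$.

\smallskip\noindent\textbf{(The case $v\nmid pw$ and $v\notin R$)}
Here $J$ has good reduction and $H'H_n/H_n$ is unramified. So both classes are
unramified.

\smallskip\noindent\textbf{(The case $v\in R\cup\{w\}$, split in $M$)}
The decomposition groups in $\Gamma$ are infinite. By local duality and the
local Euler characteristic formula, the local $H^1$ of $\Omega(\chi')$ is
torsion. So we may assume that $x$ is locally trivial.

\smallskip\noindent\textbf{(The case $v\in R$, not split in $M$)}
The character $\chi'$ ramifies above $v$, while $H_n/M$ does not. So the local
cohomology of $\F(\chi')$ vanishes.

\smallskip\noindent\textbf{(The case $v=w$, with $d$ even)}
We may assume that $\xi$ is \'etale at $w$. By (S2), $J$ acquires split
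semistable reduction over an unramified extension. By Lemma~\ref{lemetale},
both classes are unramified.

\smallskip\noindent\textbf{(The case $v\mid p$)}
Again we may assume that $\xi$ is \'etale at $v$. Choose a finite Galois
extension $E/F$ which contains $H'$, splits our characters, and over which $J$
has split semistable reduction. By Lemma~\ref{lemetale}, $\mathbf c$ becomes
unramified above $v$ over $EH_n$. At each place of $H_n$, the local classes
with this property form a space of dimension at most $N:=1+[E:F]$. This space
is stable under the decomposition group in $\cG$. Choose an element $\gamma$ of
infinite order in the pro-$p$ part of that group. It acts unipotently, so
$(\gamma-1)^N$ kills the space. Multiply $x$ by $(\gamma-1)^N$ for each prime
of $M$ above $v$. Then the invariants vanish, because the local pairings are
Galois equivariant.

\smallskip
It follows that the invariants above $\ell$ sum to zero. The prime $\ell\cO_M$
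splits completely in $H_n$, and $x_n$ is unramified there. So, up to a common
non-zero factor, each invariant is the product of the value of a conjugate of
$x_n$ on Frobenius and the value of the same conjugate of $\mathbf c$ on a
generator of tame inertia. By Lemma~\ref{lemKol}\,(2), the integral
\[
I(t_0,g):=\int_{\cG}\psi(t)^{-1}f_\ell(tt_0g)\,d\mathbf m(t)
\]
satisfies $I(t_0,gu)=I(t_0,g)$ for all $u\in SL_2(F_p)$. Since
$\bU f_\ell=f_\ell$, each $I(t_0,g)$ is a sum of $p^d$ equal terms, and hence
it is zero. This contradicts Proposition~\ref{propRat}.
\end{proof}

\begin{thm}\label{thmSel}
For every character $\chi\colon G_M\to\F^\times$, the $\Omega$-module
$\Sel_p(M,\Omega(\chi))$ is torsion.
\end{thm}

\begin{proof}
The assertion is not affected by enlarging $\F$. Take $\xi$ and $\nu$ as in
Proposition~\ref{propxi}.

Suppose that $\nu=1$. Then $\xi$ is \'etale above $p$. By the global Euler
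characteristic formula, the classes in $H^1(M,\Omega(\omega\psi))$ which are
unramified outside $R$ and $p$ form a module of rank at least $d\ge2$. If $d$
is even, their localizations at the unique prime above $w$ lie in the
unramified cohomology, which is a cyclic module. So there is a non-torsion
class satisfying the hypotheses of Proposition~\ref{propkey}. This is
impossible.

Hence $\nu=\omega\psi_0$ and $\chi'=\chi$, and $\xi$ is \'etale at $w$ if $d$ is
even. Proposition~\ref{propkey} now applies to every element of
$\Sel_p(M,\Omega(\chi))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmmain} and Corollary~\ref{cordiv}}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $p\nmid[L:M]$. Theorem~\ref{thmSel} and Lemma~\ref{lemSel} give
$\mu(LM^-_\infty/L)=0$. We pass from $LM_\infty^-$ to $L_\infty$ by a chain of
$\Z_p$-extensions. They ramify only above $p$, and no prime above $p$ splits
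completely in $LM_\infty^-$. So Lemma~\ref{lemup} proves (1).

For (2), let $L_0/M$ be the largest subextension of $L$ of degree prime to $p$.
By (1), the assertion holds for $L_0M_\infty^-M_\infty^{\cyc}/L_0$. The field
$L'$ is reached from $L_0$ by a chain of cyclic extensions of degree $p$. Then
$L'_\infty$ is reached from $L'M_\infty^-M_\infty^{\cyc}$ by a chain of
$\Z_p$-extensions. No finite prime splits completely in a cyclotomic
$\Z_p$-extension, so Lemma~\ref{lemup} applies at every step.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cordiv}]
Put $K_\infty:=K(A[p^\infty])$. The group $\Gal(K_\infty/K_1)$ is abelian, and
it is torsion-free because $p$ is odd. By the theory of complex multiplication
\cite[\S7]{ST}, an open subgroup of $(\cO_{K_1}\otimes\Z_p)^\times$ acts on the
Tate module through $N_{K_1/M}$ followed by the inverse of the reflex norm. The
kernel of the reflex norm contains the norm one torus of $F/\Q$. By our
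assumption on the dimension, it contains this torus with finite index.

The Lie algebra of the same torus is also that of the kernel of
\[
(\cO_M\otimes\Z_p)^\times\longrightarrow\Gal(M_\infty^-M_\infty^{\cyc}/M).
\]
So $K_\infty$ and $K_1M_\infty^-M_\infty^{\cyc}$ are $\Z_p^{d+1}$-extensions of
$K_1$ whose compositum is finite over each of them. Hence they coincide. By
Theorem~\ref{thmmain}\,(2), we have $\mu(K_\infty/K_1)=0$, and so
$\mu(K_\infty/K_m)=0$ for all $m\ge1$.

For large $m$, the logarithm shows that
$\Gal(K_\infty/K_{m+n})=\Gal(K_\infty/K_m)^{p^n}$ for all $n\ge0$. The formula
of \cite{CM} then reads
\[
h_{m+n}=\bigl(\mu(K_\infty/K_m)\,p^n+l_0\,n+O(1)\bigr)p^{dn},
\]
with an integer $l_0\ge0$. This gives the first assertion. Over $K_\infty$, the
fine Selmer group is a subgroup of $\Hom(X(K_\infty),A[p^\infty])$. This gives
the second.
\end{proof}

\end{document}
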